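\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\bT}{\mathbb T}\newcommand{\bH}{\mathbb H}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}\newcommand{\cT}{\mathcal T}
\newcommand{\bP}{\mathbf P}\newcommand{\bU}{\mathbf U}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}\newcommand{\rbar}{\bar r}\newcommand{\rhobar}{\bar\rho}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\Frob}{\mathrm{Frob}}\newcommand{\Art}{\mathrm{Art}}\newcommand{\WD}{\mathrm{WD}}
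\newcommand{\Kos}{\mathrm{Kos}}\newcommand{\lgth}{\mathrm{lg}}\newcommand{\tld}{\widetilde}

\title{The weight part of Serre's conjecture over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Herzig's conjecture on the Serre weights of $n$-dimensional mod $p$ Galois representations over any totally real field, including $\Q$, for representations which are tame and sufficiently generic at $p$ and have a suitable automorphic lift.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Herzig's conjecture}
A Serre weight is a simple $\overline{\F}_p[\GL_n(\F_p)]$-module. A Hecke eigenclass in the cohomology of a congruence subgroup of $\GL_n(\Z)$ with coefficients in a Serre weight gives rise to a representation $\rbar:G_\Q\to\GL_n(\overline{\F}_p)$ \cite{Sch}. The weight part of Serre's conjecture asks for the set $W(\rbar)$ of weights in which a given $\rbar$ occurs. After work of Ash and his collaborators \cite{ADP}, Herzig \cite{Her} proposed an answer $W^?(\rhobar)$ when $\rhobar=\rbar|_{G_{\Q_p}}$ is tame.

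For general $n$, the known results concern analogues of this conjecture. Le, Le Hung, Levin and Morra \cite{MLM} treat definite unitary groups, for sufficiently generic tame $\rhobar$. The work closest to ours is that of Le and Le Hung \cite{LL}. They treat $\GL_n$ over imaginary CM fields with enough places above $p$, assuming that $\rbar$ has an automorphic lift. The genericity needed for weight elimination has since been reduced in \cite{BGK}.

The restriction on the field in \cite{LL} comes from local-global compatibility at $p$ for torsion classes, due to Hevesi \cite{Hev} following \cite{ACC,CN}; see also \cite{AHTW}. Le and Le Hung observe that their argument would apply to a totally real field if this compatibility were known there. The case of $\Q$ has a further difficulty: the method of \cite{ACC,CN,Hev} studies one $p$-adic place by using the others, and $\Q$ has no others.

\subsection{Results}
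We extend the main theorem of \cite{LL} to all totally real fields. In particular we reach the setting in which the conjecture was made.

\begin{thm}\label{thm:main}
Let $F$ be a totally real field, let $n\ge2$, and let $p>2n+1$ be unramified in $F$. Let $\rbar:G_F\to\GL_n(\F)$ be absolutely irreducible, and put $\rhobar=(\rbar|_{G_{F_v}})_{v|p}$.
\begin{enumerate}
\item If $\rhobar$ is $(2n+1)$-generic, then $W(\rbar)\subset W^?(\rhobar^{\mathrm{ss}})$.
\item There is a nonzero polynomial $P\in\Z[x_1,\dots,x_n]$, independent of $p$, with the following property. Suppose that $\rhobar$ is tame and $P$-generic, and that $\rbar$ is the reduction of the representation $r_\pi$ attached to a cuspidal automorphic representation $\pi$ of $\GL_n(\A_F)$ such that
\begin{enumerate}
\item $\pi$ has weight $0$;
\item $\pi^{\ker(\GL_n(\cO_{F,p})\to\GL_n(\cO_F/p))}\ne0$; and
\item for $v\nmid p$, the Weil--Deligne representation $\WD(r_\pi|_{G_{F_v}})$ is generic, and inertia acts on it through a group of order prime to $p$.
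\end{enumerate}
Then $W(\rbar)=W^?(\rhobar)$.
\end{enumerate}
\end{thm}

\begin{rmk}\mbox{}
\begin{enumerate}
\item Like Scholze's construction of $\rbar$ over totally real fields, all our results rest on Arthur's classification \cite{Art} for $\Sp_{2n}$.
\item The hypotheses of \cite{LL} on decomposed genericity and on the image of $\rbar$ do not appear. What we need of them follows from genericity at $p$ (Lemma \ref{lem:image}).
\item The condition on inertia in (c) holds if $\pi_v$ has Iwahori fixed vectors, which is the hypothesis of \cite{LL}. Genericity means that there is no nonzero map $\WD\to\WD(1)$. It is not assumed in \cite{LL}. It is expected always to hold, and is known if $\pi$ is essentially self-dual \cite{Car} or if the parameter of $\pi_v$ has no monodromy \cite{Var}.
\item We do not remove the automorphic lift or the polynomial genericity from (2).
\end{enumerate}
\end{rmk}

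We also prove local-global compatibility for torsion classes over totally real fields, with no nilpotent ideal, at every $v|p$ with $[F_v:\Q_p]\le\frac12[F:\Q]$ (Theorem \ref{thm:lgc}). This does not cover $\Q$. We reach $\Q$ by a descent.

\subsection{Methods}
For Theorem \ref{thm:lgc} we follow the strategy of \cite{ACC,CN,Hev}. We move a torsion class to the middle degree in the boundary of a Shimura variety, here a Hilbert--Siegel variety, and use a vanishing theorem, here that of Yang and Zhu \cite{YZ}. We arrange the degree shifting so that each step is a surjection, and no nilpotents arise.

Now let $F'/F$ be cyclic of degree $p$, with group $\Theta$, and split above $p$. Theorem \ref{thm:lgc} and the method of \cite{LL} apply over $F'$. Smith theory, as used by Treumann and Venkatesh \cite{TV}, identifies the cohomology over $F$ with the Tate cohomology of $\Theta$ acting on the cohomology complex over $F'$. This gives (1).

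For (2) we must show that this Tate cohomology is nonzero. Because there are no nilpotents, we can compute the generic length of the patched complex over $F'$ exactly, and it is prime to $p$. If the Tate cohomology vanished, then the Koszul complex on any $\Theta$-stable system of coordinates would have Euler characteristic divisible by $p$. Such coordinates need not exist, because $F'/F$ is ramified. We obtain them by making the ramified place a Taylor--Wiles place. The level at that place has to stay finite, and \S\ref{sec:homological} shows that a large finite level suffices.

\subsection{Notation}
Let $E/\Q_p$ be a finite extension with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We enlarge $E$ freely. Throughout, $n\ge2$, $p>2n+1$, $F$ is totally real, $f=[F:\Q]$ and $D=fn(n+1)/2$.

We use the normalizations of \cite{Her}, which are dual to those of \cite{ACC}. Thus $\Frob_v$ is arithmetic, $\Art$ sends uniformizers to $\Frob_v$, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $1$. For an irreducible representation $\pi_0$ of $\GL_n(F_v)$ put $\cL(\pi_0)=\mathrm{rec}(\pi_0|\det|^{(1-n)/2})^\vee$.

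Genericity of $\rhobar$, the set $W^?(\rhobar)$, the components $\mathcal C_\sigma$, the weight $\eta=(n-1,\dots,0)$ and the rings $R^\tau_{\rhobar}$, $R^t_{\rhobar}$ are as in \cite{LL}. We write $\sigma(\tau)$ for the Deligne--Lusztig representation attached to a tame type $\tau$. If $(\pi_0\otimes\sigma(\tau))^{\GL_n(\cO_v)}\ne0$, then $\cL(\pi_0)$ has inertial type $\tau$ \cite[\S2.5]{MLM}.

\section{Preliminaries}

\subsection{Locally symmetric spaces}
Let $X=\GL_n(F_\infty)/\mathrm{SO}_n(F_\infty)\mathbb R_{>0}$, and for $K=\prod K_v$ compact open put
\[Y(K)=\GL_n(F)\backslash X\times\GL_n(\A_F^\infty)/K.\]
We always assume that $K_{v_i}$ is pro-$l_i$ for two places $v_1,v_2$ of distinct residue characteristics $l_1,l_2\ne p$. Then $Y(K)$ is an orientable manifold of dimension $D-1$.

Let $S$ be a finite set of finite places containing those above $p$, with $K_w=\GL_n(\cO_w)$ for $w\notin S$. An $\cO[K_S]$-module $V$ gives a local system on $Y(K)$, and the spherical Hecke algebra $\bT^S$ acts on its cohomology. Put $P_w(X)=\sum_i(-1)^iq_w^{\binom i2}T_{w,i}X^{n-i}$. Every mod $p$ eigensystem has a Galois representation in which $\Frob_w$ has characteristic polynomial $P_w$ \cite[Corollary V.4.3]{Sch}. We write $\fm$ for the maximal ideal attached to $\rbar$.

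The set $W(\rbar)$ consists of the simple $\F[\GL_n(\cO_F/p)]$-modules $\sigma$ with $R\Gamma(Y(K),\sigma)_\fm\ne0$ for some $S$ and some $K$ with $K_v=\GL_n(\cO_v)$ for all $v|p$.

\subsection{Images of generic representations}
Recall that $\rbar$ is \emph{decomposed generic} if there are infinitely many primes $l$, split completely in $F$, such that for all $w|l$ the eigenvalues of $\rbar(\Frob_w)$ satisfy $\alpha_i/\alpha_j\neq l$ for $i\ne j$.

\begin{lemma}\label{lem:image}
Suppose that $p$ is unramified in $F$ and that $\rbar$ is absolutely irreducible.
\begin{enumerate}
\item If $\rhobar$ is $(2n+1)$-generic, then $\rbar$ is decomposed generic, and we may take $l\not\equiv1\bmod p$.
\item There is a nonzero polynomial $P$, depending only on $n$, such that if $\rhobar$ is tame and $P$-generic, then $H=\rbar(G_{F(\zeta_p)})$ is enormous in the sense of \cite[\S6.2]{ACC}.
\end{enumerate}
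\end{lemma}
\begin{proof}
The inertial characters of $\rhobar_v^{\mathrm{ss}}$ are $\chi_i=\omega_a^{\sum_{j<a}p^j\mu_{j,i}}$. Here $\omega_a$ is a fundamental character, and each $\mu_j$ is a permutation of a component of the weight $\mu$ to which genericity refers. We use the following observation. If $\sum_{j<a}p^jd_j\equiv0\bmod p^a-1$ and $|d_j|\le B(p-1)$ for all $j$, then $d_0$ is congruent mod $p$ to an integer in $[-B,B]$.

Let $g\in I_{\Q_p}\subset G_\Q$ lift a generator of tame inertia. Each conjugate of $g$ lifts a generator of tame inertia at a $p$-adic place of $F$. In (1), the observation with $B=1$ gives $\chi_i/\chi_j\ne\bar\epsilon$. So Chebotarev's theorem applied to $g$ proves (1).

For (2), let $P_B=B!\prod(\sum c_ix_i-c)$. The product is over integers $|c|\le nB$ and nonzero $(c_i)\in\Z^n$ with $\sum c_i=0$ and $|c_i|\le B$. If $\rhobar$ is $P_B$-generic, then $p>B$ and the eigenvalues $t_i$ of $\rbar(g)$ satisfy $\prod t_i^{c_i}\ne1$ for all such $(c_i)$. Take $B\ge n$. If $H$ were reducible, then $\rbar\cong\rbar\otimes\chi$ for a nontrivial power $\chi$ of $\bar\epsilon$. Then $\chi^n=1$ and $t_i/t_j=\chi(g)$ for some $i\ne j$, which is impossible. So $H$ is absolutely irreducible, hence adequate \cite{GHTT}. It remains to show that for large $B$ the regular semisimple elements of $H$ span $M_n$.

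If not, take an ultraproduct of counterexamples as $B\to\infty$. We get irreducible groups $H\subset G\subset\GL_n(\mathbf k)$, with $[G,G]\subset H$ and $\mathbf k$ algebraically closed of characteristic $0$. Let $\mathbf H\subset\mathbf G$ be the Zariski closures of $\mathbf k^\times H$ and $\mathbf k^\times G$. The condition on the $t_i$ shows that $\mathbf G$ contains a maximal torus $T$ of $\GL_n$. By irreducibility, $N_{\mathbf G}(T)$ permutes the coordinates transitively. Taking commutators gives $T\subset\mathbf H$. Each component of $\mathbf H$ contains a coset of $T$ in $N(T)$, hence a regular semisimple element. So the regular semisimple elements of $H$ are dense in $\mathbf H$ up to scalars, and they span $M_n$. This contradicts \L o\'s's theorem.
\end{proof}

\subsection{Smith theory}
Let $\Theta$ be cyclic of order $p$, with generator $\theta$, and let $k$ be a field of characteristic $p$. A complex $C$ of $k[\Theta]$-modules with bounded cohomology is \emph{Tate acyclic} if $\widehat H^*(\Theta,C)=0$. Equivalently, $H^j(\Theta,C)=0$ above the top degree of $C$.

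This property passes to cones, to summands and to tensor products with finite-dimensional representations. For uniformly bounded complexes it passes to filtered colimits, products and homotopy limits. A Tate acyclic complex with finite-dimensional cohomology is perfect over $k[\Theta]$.

The next result is a version of \cite[\S\S4--5]{TV} with coefficients. A prime denotes the corresponding object over $F'$.

\begin{prop}\label{prop:smith}
Let $F'/F$ be Galois with group $\Theta$ and split at $S$. Let $K'=\prod K'_{v'}$ be $\Theta$-stable, with $K'_{v'}=K_v$ for $v'|v\in S$. Let $V$ be a finite smooth $\F[K_S]$-module and let $\rbar$ be absolutely irreducible.
\begin{enumerate}
\item $Y'(K')^\Theta$ is a finite disjoint union of spaces $Y(K_j)$ with $K_{j,S}=K_S$. One of the $K_j$ is $K'^\Theta$.
\item $R\Gamma(Y'(K'),V^{\otimes p})_{\fm'}$ is Tate acyclic if and only if $H^*(Y(K_j),V)_\fm=0$ for all $j$.
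\end{enumerate}
\end{prop}
\begin{proof}
The group $\GL_n(F')$ acts freely on $X'\times\GL_n(\A^\infty_{F'})/K'$. By Hilbert's Theorem 90, each fixed point of $Y'(K')$ lifts to a fixed point of this product. We have $X'^\Theta=X$. Decomposing the fixed points of the second factor into $\GL_n(\A_F^\infty)$-orbits gives (1).

Tate cohomology is unchanged by restriction to the fixed locus, since $\Theta$ acts freely on the complement. Also $\widehat H^*(\Theta,V^{\otimes p})=V^{(p)}\otimes\widehat H^*(\Theta,\F)$, where $V^{(p)}$ is the Frobenius twist. This gives a spectral sequence
\[E_2^{a,b}=\bigoplus_jH^a(Y(K_j),V^{(p)})\Rightarrow\widehat H^{a+b}\big(\Theta,R\Gamma(Y'(K'),V^{\otimes p})\big).\]
It degenerates. Indeed, Steenrod's total power of $x\in H^a(Y(K_j),V)$ lies in $H^{pa}_\Theta(Y(K_j),V^{\otimes p})$, and its leading term is a unit multiple of $x^{(p)}$. This is checked on each $a$-cell, where it is the case of a sphere with constant coefficients.

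Let $w$ be a split place at which $K'$ is hyperspecial. The operator $\prod_{w'|w}T_{w',i}$ acts on $E_2$ as $T_{w,i}$. This is because the fixed sheets of the Hecke correspondence are the diagonal ones, and the other sheets contribute a sheaf whose stalks are free over $\F[\Theta]$. Now localize at the $p$-th powers of the eigenvalues given by $\fm$.

On the right only $\Theta$-invariant eigensystems contribute, so by Chebotarev's theorem only $\fm'$ does. On the left, after undoing the Frobenius twist, we get the eigensystems whose Galois representation agrees with $\rbar$ on $G_{F'}$. As $p>n$, the restriction $\rbar|_{G_{F'}}$ is absolutely irreducible. As $\Theta$ has no nontrivial character in characteristic $p$, its only extension to $G_F$ is $\rbar$.
\end{proof}

\subsection{Homological lemmas}\label{sec:homological}
Let $\Lambda=k[g_1,\dots,g_n]/(g_1^b,\dots,g_n^b)$ and $1\le e\le b/3$. Call a perfect complex of $\Lambda$-modules \emph{$e$-torsion} if each $g_i^e$ acts on it as zero in the derived category. We write $\Kos(C;\mathbf x)$ for the Koszul complex of $C$ on a sequence $\mathbf x$, and $\chi$ for the Euler characteristic over $k$.

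The invariant in the next lemma should be thought of as the Euler characteristic of a lift to $k[[g_1,\dots,g_n]]$.

\begin{lemma}\label{lem:chi}
There is an integer-valued function $\tld\chi$ on $e$-torsion complexes which is additive on exact triangles of such complexes, and which satisfies $\tld\chi(\Kos(B;\mathbf g))=\chi(B\otimes^{\mathbf L}_\Lambda k)$ for every perfect $B$.
\end{lemma}
\begin{proof}
Let $K$ be a bounded complex of finite free modules with homotopies $dh_i+h_id=g_i^e$. Put $H=H^*(K/(g_1^e,\dots,g_n^e))$. If $x\in K$ represents a class in $H$, write $dx=\sum g_i^ey_i$ and set $\beta_i[x]=[y_i]$. Since $b\ge3e$, these Bockstein operators are well defined, have square zero and anticommute. So $H$ is a graded module over the exterior algebra $\mathcal E$ on $\beta_1,\dots,\beta_n$.

The $h_j$ act on $H$, and $\beta_ih_j+h_j\beta_i=\delta_{ij}$. Hence $\beta_i$ is exact on $\bigcap_{j<i}\ker\beta_j$, and $\dim H=2^n\dim\mathrm{soc}\,H$. Thus $H$ equals its injective hull, and is free. Put $\tld\chi(K)=\chi(\mathrm{soc}\,H)$.

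An exact triangle gives a long exact sequence $H_1\to H_2\to H_3\to H_1[1]$ of free $\mathcal E$-modules. If $Z$ is the kernel of one of these maps, then $Z\cong\Omega^3Z[1]$ up to free summands, where $\Omega$ denotes the syzygy. Each $\Omega$ raises the lowest degree of the non-free part by at least one. Hence $Z$ is free. The sequence therefore stays exact on socles, which gives additivity.

By additivity it suffices to prove the formula for $B=\Lambda$. Then $H$ has dimension $2^n$ and top degree $0$, so its socle is a line in degree $0$.
\end{proof}

\begin{prop}\label{prop:divisible}
Given integers $a,c,L$ there is an integer $b_0$ with the following property. Let $b\ge b_0$. Let $\bH$ be a commutative $\Lambda$-algebra with a $\Lambda$-linear action of $\Theta$, and let $\mathbf x\in\bH^a$ be a sequence permuted by $\Theta$. Let $C$ be a $\Theta$-equivariant complex of $\bH$-modules, and put $C^0=C\otimes^{\mathbf L}_\Lambda k$. Assume that
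\begin{enumerate}
\item $C^0$ has cohomology in degrees $[0,L]$ and is Tate acyclic;
\item an element of $\GL_a(\bH)$ carries $\mathbf x$ to a sequence $(g_1+\nu_1,\dots,g_n+\nu_n,\mathbf z)$, where each $\nu_i^c$ kills $H^*(C)$; and
\item $\Kos(C^0;\mathbf z)$ has finite-dimensional cohomology.
\end{enumerate}
Then $p$ divides $\chi(\Kos(C^0;\mathbf z))$.
\end{prop}
\begin{proof}
Let $m\ge c(L+1)$ be a power of $p$. Put $e=m(L+a+1)$ and $b_0=3e$. Recall that if a complex has cohomology in $j$ consecutive degrees, then an endomorphism killing its cohomology has $j$-th power zero in the derived category.

The complex $C$ is an iterated extension of copies of $C^0$, so it has cohomology in $[0,L]$. Hence $(g_i+\nu_i)^m=g_i^m$ on $C$ in $\mathbf D(\bH)$, and so on every Koszul complex of $C$. By (3), $B=\Kos(C;\mathbf z)$ is perfect over $\Lambda$. Replacing one entry at a time gives
\[\Kos(B;(g_1+\nu_1)^m,\dots,(g_n+\nu_n)^m)\cong\Kos(B;g_1^m,\dots,g_n^m).\]
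The analogous complexes with exponents between $1$ and $m$ are all $m$-torsion. By the octahedral axiom and Lemma \ref{lem:chi}, $\tld\chi$ is linear in each exponent. Dividing by $m^n$, we find that $K=\Kos(C;\mathbf x)$ satisfies
\[\tld\chi(K)=\tld\chi(\Kos(B;\mathbf g))=\chi(\Kos(C^0;\mathbf z)).\]

Now $K$ is $\Theta$-equivariant, and $K\otimes^{\mathbf L}_\Lambda k$ is Tate acyclic with finite-dimensional cohomology. So $K$ is perfect over $\Lambda[\Theta]$. Its cohomology lies in degrees $[-a,L]$ and is killed by $g_i^m$, so $g_i^e$ is zero on $K$ in $\mathbf D(\Lambda[\Theta])$. Therefore each $K_j=K\otimes^{\mathbf L}_{k[\Theta]}k[\Theta]/(\theta-1)^j$ is $e$-torsion. By additivity, $\tld\chi(K)=p\,\tld\chi(K_1)$.
\end{proof}

\section{Local-global compatibility}

\subsection{The statement}
Let $v$ be a finite place and $\Xi$ a finite-dimensional smooth $E$-representation of $K_v$. We define a reduced $\cO$-flat quotient $R_v(\Xi)$ of the lifting ring of $\rbar|_{G_{F_v}}$. Its points are the lifts with the inertial type of $\cL(\pi_0)$, for some irreducible $\pi_0$ with $(\pi_0\otimes\Xi)^{K_v}\ne0$. If $v|p$, the lifts are required to be potentially semistable of weight $\eta$.

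Suppose that $v\nmid p$ and that $K_v$ lies between the Iwahori subgroup and its pro-$v$ radical. There are commuting invertible Hecke operators $t_{v,i}(a)$, for $a\in F_v^\times$ \cite[\S2.2]{ACC}. For $a=\mathrm{diag}(a_i)$ dominant, $\prod t_{v,i}(a_i)$ is a unit multiple of $[K_vaK_v]$. If the $t_{v,i}$ act on a nonzero vector of $\pi_0$ by characters $\chi_i$, then $\cL(\pi_0)^{\mathrm{ss}}=\bigoplus\chi_i\circ\Art^{-1}$.

We call $v$ a \emph{Taylor--Wiles place} if $q_v\equiv1\bmod p$ and $\rbar$ is unramified at $v$ with distinct Frobenius eigenvalues $\alpha_1,\dots,\alpha_n$. Any lift of $\rbar|_{G_{F_v}}$ is then a sum of characters $\gamma_i$, with $\gamma_i$ lifting $\alpha_i$.

\begin{thm}\label{thm:lgc}
Suppose that $F\ne\Q$ and that $\rbar$ is absolutely irreducible and decomposed generic. Let $K\subset\GL_n(\widehat\cO_F)$, let $V$ be a smooth $\cO[K_S]$-module of finite length, and let $A$ be the image of $\bT^S$ in the endomorphisms of $H=H^*(Y(K),V)_\fm$.
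\begin{enumerate}
\item There is a lift $r_A:G_{F,S}\to\GL_n(A)$ of $\rbar$ with $\det(X-r_A(\Frob_w))=P_w(X)$ for $w\notin S$.
\item Let $v\in S$, and if $v|p$ assume that $[F_v:\Q_p]\le f/2$. If the annihilator of $\Xi$ in $\cO[K_v]$ kills $V$, then $r_A|_{G_{F_v}}$ is a point of $R_v(\Xi)$.
\item Let $v\in S$ be a Taylor--Wiles place, with $K_v$ as above and acting trivially on $V$. On the localization of $H$ at $(t_{v,i}(\varpi_v)-\alpha_i)_i$ we have $t_{v,i}=\gamma_i\circ\Art$.
\end{enumerate}
\end{thm}

By Carayol's theorem on fields of definition, we may treat separately each degree $i$ and each eigenspace for $\pi_0(\GL_n(F_\infty))$. Twisting by quadratic characters unramified at $S$, we reduce to the trivial eigenspace. (Two choices with disjoint conductors show that $r_A$ is unramified outside $S$.) So in this section we replace $\mathrm{SO}_n$ by $\mathrm O_n$ in the definition of $Y(K)$.

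\subsection{The symplectic group}\label{sec:sp}
Let $\tld Y(\tld K)$ be the locally symmetric space of $\Sp_{2n}/F$, of complex dimension $D$, and let $\partial$ be its Borel--Serre boundary. Let $\bP=\GL_n\ltimes\bU$ be the Siegel parabolic, with $\GL_n$ the lower right block. The unnormalized Satake map $\tld\bT^S\to\bT^S$ corresponds to
\[r\mapsto\tld r=r\oplus\epsilon^n\oplus r^\vee\epsilon^{2n}.\]
Let $\tld\fm$ be the preimage of $\fm$. We use three known facts.

\smallskip
(S1) Let $\Pi$ be a discrete cohomological automorphic representation of $\Sp_{2n}(\A_F)$. It has a de Rham Galois representation $\rho_\Pi$ of dimension $2n+1$, unramified at the places $w\nmid p$ where $\Pi$ is. Its Hodge--Tate weights are $0,\dots,2n$ at each embedding where the weight of $\Pi$ is trivial. If $\Pi_v$ has the cuspidal support of the unnormalized induction $\mathrm{Ind}_\bP\pi_0$, then
\[\WD(\rho_\Pi|_{G_{F_v}})^{\mathrm{ss}}=\big(\cL(\pi_0)\oplus\WD(\epsilon^n)\oplus\cL(\pi_0)^\vee\otimes\WD(\epsilon^{2n})\big)^{\mathrm{ss}}.\]
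This follows from \cite[Theorem 1.5.2]{Art} as in \cite[\S V.1]{Sch}, together with \cite{Car} and the compatibility of packets with cuspidal support \cite{Moe,Xu}.

\smallskip
(S2) If $\tld{\rbar}$ is decomposed generic, then $H^j(\tld Y,\F)_{\tld\fm}=0$ for $j<D$ and $H_c^j(\tld Y,\F)_{\tld\fm}=0$ for $j>D$. This is the main theorem of \cite{YZ}, applied to the Hilbert--Siegel variety of which $\tld Y$ is a component. That theorem requires $p$ to exceed the Coxeter number $2n$, and its genericity condition depends only on the adjoint parameter.

\smallskip
(S3) Mod $p$ eigensystems for general linear and symplectic groups over $F$ have Galois representations \cite[Theorem IV.3.1, \S V]{Sch}.

\smallskip
Fix $v\in S$ and a prime $l$ as in the definition of decomposed genericity. Let $\psi$ be a Dirichlet character of prime order $\ell>\max(p,f,\#\rbar(G_F))$ which is unramified and nontrivial at $l$ and at the primes below $S$. Such characters exist by the Grunwald--Wang theorem. Cup product with $\psi\circ\det$ lets us replace $\rbar$ by $\rbar\otimes\psi$, after enlarging $S$ and twisting $V$ at the new places.

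Let $g\in W_{F_v}$ lift $\Art(\varpi_v)$. Looking at the $\ell$-parts of eigenvalues, we see that after the twist:
\begin{itemize}
\item[(G1)] $\tld{\rbar}$ is decomposed generic, and its three summands are distinct;
\item[(G2)] the eigenvalues of $\rbar(g)$ are the only $n$ eigenvalues of $\tld{\rbar}(g)$ with product $\det\rbar(g)$, and their ratios with the other eigenvalues are not in $\F_p^\times$.
\end{itemize}

Consider a boundary stratum with Levi $\prod_j\GL_{n_j}\times\Sp_{2n_0}$. If it contributes to $H^*(\partial)_{\tld\fm}$, then (S3) writes $\tld{\rbar}$ as a sum of dual pairs of dimensions $n_j$ and one further summand. By (G1), only the Siegel stratum contributes.

Let $\Sigma$ be the set of $p$-adic places other than $v$; in all our applications it is nonempty. Fix $k>2n(n+1)$ and an embedding $\tau_0:F\to E$ inducing a place of $\Sigma$. Let $\mathrm{Sym}^k$ be the symmetric power of the standard representation of $\Sp_{2n}$ at $\tau_0$.

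Let $\cV$ be a $\tld K_S$-stable lattice in the tensor product of $\mathrm{Sym}^k$ with a smooth representation. By d\'evissage and the Hochschild--Serre spectral sequence, (S2) and the statement about strata hold for $\cV/\varpi$. Hence
\begin{equation}\label{eq:middle}
H^D(\tld Y,\cV)_{\tld\fm}\text{ is torsion free and surjects onto }H^D(\partial,\cV)_{\tld\fm}.
\end{equation}

By Kostant's theorem, a small central unit $u\in\cO_F^\times$ acts on each constituent of $H^*(\mathrm{Lie}\,\bU,\cV[1/p])$ by a character $\prod\tau(u)^{k_\tau}$, with $|k_{\tau_0}|>n(n+1)\ge|k_\tau|$ for $\tau\ne\tau_0$. As $f\ge2$, this character is nontrivial on every finite index subgroup of $\cO_F^\times$. Thus $H^*(\partial,\cV)_{\tld\fm}$ is torsion. So $H^D(\tld Y,\cV)_{\tld\fm}[1/p]$ is interior, and is a sum of contributions of discrete automorphic representations.

\subsection{Degree shifting}
Put $K_\bP=K\ltimes\bU(\widehat\cO_F)$. We use levels $\tld K=K_\bP\tld K(\mathfrak b)$, where $\tld K(\mathfrak b)$ is a deep principal congruence subgroup with $\mathfrak b$ supported on $S$. The space $Y^\bP$ attached to $\bP$ and $K_\bP$ is open and closed in the Siegel stratum, and is a torus bundle over $Y(K)$.

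Passing to a subgroup of $\bU(\widehat\cO_F)$ of index prime to $p$ does not change the cohomology of $Y^\bP$. So $\bT^S$ acts on this cohomology, and extension by zero is $\tld\bT^S$-equivariant (cf.\ \cite[\S3]{NT}).

At $v$ we use the operators $[K_vaK_v]$, where either $a=\varpi_v$ is scalar, or we are in case (3) and $a\in M_n(\cO_v)$ is dominant. We write $z$ for the first of these. The group $\tld K_v$ has an Iwahori factorization, and $a$ contracts its lower unipotent part $\overline U_v$. The cosets in $\tld K_va\tld K_v$ are represented by the elements $\bar u\kappa a$, where $\kappa a$ runs over $K_vaK_v/K_v$ and $\bar u$ over $\overline U_v/\kappa a\overline U_v(\kappa a)^{-1}$. It follows that $[\tld K_va\tld K_v]$ preserves the functions supported on $\bP(F_v)\tld K_v$, and that only the terms with $\bar u=1$ contribute at the identity. So extension by zero intertwines $[K_vaK_v]$ with $[\tld K_va\tld K_v]$. ``Hecke equivariant'' will include these operators.

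\begin{prop}\label{prop:shift}
Assume (G1), and let the annihilator of $\Xi$ kill $V$. Put $s=\frac{n(n+1)}2\sum_{w\in\Sigma}[F_w:\Q_p]$. If $i\ge D-s$, then $H^i(Y(K),V)_\fm$ is a Hecke equivariant subquotient of some $H^D(\tld Y(\tld K),\cV)_{\tld\fm}$. Here $\cV[1/p]$ embeds in $\Xi\otimes\mathrm{Sym}^k\otimes\Xi'$, with $\Xi'$ a smooth representation of $\tld K_{S-\{v\}}$.
\end{prop}
\begin{proof}
Let $\cO_\Xi$ be the image of $\cO[K_v]$ in $\mathrm{End}\,\Xi$. We consider modules $\cN$ over $\cO_\Xi[K_{\bP,S-\{v\}}]$, with $\bU(\cO_v)$ acting trivially. Write $H^j(\cN)$ for the summand of $H^j(Y^\bP,\cN)_\fm$ on which $z$ is invertible.

If $v|p$, then $z$ acts nilpotently on the higher cohomology of $\bU(\cO_v)$ with finite trivial coefficients. So in all cases, for $\cN$ finite and smooth, the Leray spectral sequence reads
\[E_2^{a,b}=H^a(Y(K),H^b(U,\cN))_\fm\Rightarrow H^{a+b}(\cN),\qquad U=\prod_{w\in\Sigma}\bU(\cO_w)\cong\Z_p^s.\]
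The same holds with $p^eU$ in place of $U$.

First take $\cN=V\otimes\wedge^sU$, so that the top row is $H^*(Y(K),V)_\fm$. For large $e$, corestriction from $p^eU$ to $U$ is an isomorphism on the top row and zero on the other rows. By induction on the page, for all the groups $p^eU$ at once, every differential leaving the top row vanishes. So $H^{i+s}(\cN)$ surjects onto $H^i(Y(K),V)_\fm$.

Next let $j\ge D$ and let $\cN$ be any finite smooth module. Let $\cN_e\supset\cN$ be induced from the restriction of $\cN$ to the subgroup in which $U$ is replaced by $p^eU$. Then $\varinjlim_eH^j(\cN_e)=H^j(Y(K),\cN)_\fm$, which vanishes since $\dim Y(K)<D$. So for large $e$ the connecting map
\[H^{j-1}(\cN_e/\cN)\to H^j(\cN)\]
is surjective. Repeating this, we find a finite $\cN$ such that $H^D(\cN)$ surjects onto $H^i(Y(K),V)_\fm$.

Apply the construction once more, with $j=D$. A small open subgroup $K''\subset K_{\bP,S-\{v\}}$ acts trivially on $\cN_e$, and on $\mathrm{Sym}^k$ modulo a power of $\varpi$ killing $\cN_e$. So a sum $\cV_0$ of copies of $\cO_\Xi\otimes\mathrm{Ind}_{K''}\mathrm{Sym}^k$ surjects onto $\cN_e$. Let $\cV\subset\cV_0$ be the preimage of $\cN$. The connecting map factors through $H^D(\cV)$, so $H^D(\cV)\to H^D(\cN)$ is surjective.

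For $\mathfrak b$ deep enough, the action on $\cV$ extends to $\tld K$. Then $H^D(\cV)$ embeds in $H^D(\partial,\cV)_{\tld\fm}$, and we conclude by \eqref{eq:middle}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lgc}}
The centre of $\GL_n(\A_F^\infty)$ acts on $H$ through a ray class group. Its only residual eigencharacter is $\bar\omega=(\bar\epsilon^{-\binom n2}\det\rbar)\circ\Art$. Localize the group $H^D$ of Proposition \ref{prop:shift} further at $z-\bar\omega(\varpi_v)$, and in case (3) at the given eigenvalues. Let $\mathbf T$ be the algebra generated on it by $\tld\bT^S$ and, in case (3), by the operators at $v$.

This algebra is $\cO$-flat and reduced. For reducedness in case (3), note that $\tld{\rbar}(g)$ has distinct eigenvalues. So each $\Pi_v$ that occurs is a constituent of a principal series with regular character, and the torus acts semisimply on its Jacquet module.

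Let $\rho=\prod_\Pi\rho_\Pi$; its characteristic polynomials have coefficients in $\mathbf T$. If $i\ge D-s$, we obtain a homomorphism $\lambda:\mathbf T\to A$, where in case (3) we adjoin the $t_{v,i}$ to $A$. If $v\nmid p$, then $s=D$ and there is no condition on $i$.

\smallskip
\emph{Proof of (1).} We use the twisting argument of \cite[\S V.3]{Sch}, and here $\rbar$ denotes the untwisted representation. Take $v\nmid p$. For each $\psi$ we get a determinant $D_\psi$ of $G_F$ over $A$, unramified outside $S$ and the conductor of $\psi$.

If $\psi(h)\ne1$, the characteristic polynomial of $h\in G_F$ has three residually coprime factors, corresponding to the three summands. Let $P_h^\psi$ be the first factor with the twist by $\psi(h)$ undone. It is locally constant in $h$, and equals $P_w$ for $h=\Frob_w$. So $P_h^\psi=P_h^{\psi'}$ whenever both are defined. Taking $\psi$ and $\psi'$ of disjoint conductors, we see that these functions come from a single function $h\mapsto P_h$ on $G_{F,S}$.

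Let $-t(h)$ be the coefficient of $X^{n-1}$ in $P_h$. The trace of $D_\psi$ is $\psi t+\epsilon^n+\psi^{-1}t'$, with $t'$ also a function on $G_{F,S}$. It satisfies the pseudocharacter identity in $2n+2$ variables $h_j$. The map $G_F\to G_{F,S}\times\mu_\ell$ is surjective, so we may extract the coefficient of $\prod\psi(h_j)$. Thus $t$ satisfies the same identity.

Since $t(1)=n$ and $p>2n+1$, setting variables equal to $1$ shows that $t$ is a pseudocharacter of dimension $n$. It is residually absolutely irreducible, so $t=\mathrm{tr}\,r_A$ for a representation $r_A$. In the same way $t'$ is the trace of a representation. Comparing factors gives $P_h=\det(X-r_A(h))$. So $D_\psi$ is the determinant of $\tld{r_A\otimes\psi}$.

\smallskip
\emph{Proof of (2) and (3).} Poincar\'e duality and \cite[Theorem 4.2]{NT} replace $(i,V,\Xi,r_A)$ by $(D-1-i,V^\vee,\Xi^\vee,r_A^\vee\epsilon^{n-1})$, possibly changing the sign eigenspace. If $v|p$, our hypothesis says that $2s\ge D$. So we may assume that $i\ge D-s$. We twist so that (G1) and (G2) hold.

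Consider a point of $\mathbf T$, coming from $\Pi$. By Jacquet's lemma, $\Pi_v$ has the cuspidal support of $\mathrm{Ind}_\bP\pi_0$, for an irreducible $\pi_0$ with $(\pi_0\otimes\Xi)^{K_v}\ne0$ and with the given Hecke eigenvalues at $v$. In particular the central character $\omega$ of $\pi_0$ has $\omega(\varpi_v)\equiv\bar\omega(\varpi_v)$.

We claim that $\rho_\Pi|_{G_{F_v}}$ has a quotient $\rho_\Pi^+$ such that $\WD(\rho_\Pi^+)^{\mathrm{ss}}=\cL(\pi_0)^{\mathrm{ss}}$, the eigenvalues of $\rho_\Pi^+(g)$ lift those of $\rbar(g)$, and $\rho^+_\Pi$ has weight $\eta$ if $v|p$. If $v\nmid p$, this follows from (S1) and (G2).

If $v|p$, then $D_{\mathrm{pst}}(\rho_\Pi^\vee)$ has Hodge slopes $0,\dots,2n$. Since $\omega(\varpi_v)$ is a unit, the $n$ Newton slopes coming from $\cL(\pi_0)^\vee$ have sum $\binom n2$. The Newton polygon lies above the Hodge polygon, so these slopes are at most $n-1$ and the others are at least $n$. The part of slope at most $n-1$ is therefore a weakly admissible subobject. This gives $\rho_\Pi^+$, with $\det\rho_\Pi^+=\epsilon^{\binom n2}(\omega\circ\Art^{-1})$. Now (G2) completes the proof of the claim.

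We finish as in \cite[\S3]{CN}. Let $\mathcal R=\mathbf T[\rho(G_F)]$, and let $e\in\mathbf T[\rho(g)]$ be the idempotent belonging to the eigenvalues of $\rbar(g)$. By \cite[Theorem 1.4.4]{BC}, $e\mathcal Re\cong M_n(\mathbf T)$. By the claim, $h\mapsto e\rho(h)e$ is a representation $\rho^+:G_{F_v}\to\GL_n(\mathbf T)$ specializing to each $\rho_\Pi^+$. As $\mathbf T$ is reduced and flat, $\rho^+$ is a point of $R_v(\Xi)$, and in case (3) its characters are the $t_{v,i}\circ\Art^{-1}$.

The image of $A[G_F]$ under $\tld r_A$ is $M_n(A)\times A\times M_n(A)$, whose trace form is perfect. Since $\mathrm{tr}\,\tld r_A=\lambda\circ\mathrm{tr}\,\rho$, the representation $r_A$ extends to a homomorphism $\mathcal R\to M_n(A)$. This sends $e$ to $1$. Hence $r_A|_{G_{F_v}}\cong\lambda\circ\rho^+$. \qed

\section{Patching functors}

\subsection{The axioms}
Let $\Gamma=\GL_n(\cO_F/p)$. In \cite[\S3.1]{LL} one is given a perfect complex $C$ of $S_\infty[\Gamma]$-modules, with an algebra of endomorphisms which modulo a nilpotent ideal is a quotient of $R^p\widehat\otimes R^t_{\rhobar}$. Here $R^p$ is $\cO$-flat and equidimensional. Put $C(V)=C\otimes^{\mathbf L}_{\cO[\Gamma]}V$. The axiom is that $C(\sigma(\tau)^\circ)$ is supported on $R^p\widehat\otimes R^\tau_{\rhobar}$ for every lattice $\sigma(\tau)^\circ$. We write $\lgth_\fp$ for the alternating sum of the lengths of cohomology at a prime $\fp$.

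\begin{thm}[Le--Le Hung]\label{thm:LL}
If $\rhobar$ is $(2n+1)$-generic and $C(\sigma)\ne0$, then $\sigma\in W^?(\rhobar^{\mathrm{ss}})$. Moreover, there is a polynomial $P$ such that the following hold whenever $\rhobar$ is tame and $P$-generic, $\sigma\in W^?(\rhobar)$, and $R_{\rhobar}^\tau\ne0$.
\begin{enumerate}
\item $\rhobar\in\mathcal C_\sigma$, the type $\tau$ is $2n$-generic, and $R^\tau_{\rhobar}$ is geometrically integral.
\item Suppose that $R^p/\varpi$ is generically reduced. Let $\fQ$ be a minimal prime of $R^p$, and let $\fQ_\tau$ be the corresponding minimal prime of $R^p\widehat\otimes R_{\rhobar}^\tau$. Let $\fp\supset\fQ$ be a generic point of the preimage of $\mathcal C_\sigma$. Then $\lgth_\fp C(\sigma)=\lgth_{\fQ_\tau}C(\sigma(\tau)^\circ)$.
\end{enumerate}
\end{thm}
\begin{proof}
The first assertion is \cite[Theorem 3.1.3]{LL}. Part (1) is the choice of $P$ in the proofs of \cite[Theorems 3.1.13 and 4.2.1]{LL}; it is made one place at a time. If $\sigma$ is an outer weight of $\sigma(\tau)$, then (2) is \cite[Lemma 3.1.9]{LL}. Each $\tau$ as above has an outer weight in $W^?(\rhobar)$ \cite[\S2.5]{LL}. The proofs of \cite[Theorems 3.1.12 and 3.1.13]{LL} join any two weights in $W^?(\rhobar)$ by a chain whose consecutive terms are outer weights of a common such $\tau$. This gives (2) in general; cf.\ \cite[Remark 3.1.14(2)]{LL}.
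\end{proof}

\subsection{The auxiliary field}\label{sec:aux}
For the rest of this section we assume the hypotheses of Theorem \ref{thm:main}(2), with $P$ the product of the polynomials in Lemma \ref{lem:image} and Theorem \ref{thm:LL}.

Choose places $v_1,v_2$, at which $\pi$ is unramified, above two different primes $l$ as in Lemma \ref{lem:image}(1). Let $S$ consist of $v_1,v_2$, the places above $p$, and the places where $\pi$ ramifies. Let $K_{v_i}$ be the pro-$v_i$ Iwahori subgroup, and let $K_v=\GL_n(\cO_v)$ at all other places. For $v\in S$ we define a quotient $R_v$ of the lifting ring.
\begin{itemize}
\item For $v|p$, let $R_v=R^t_{\rhobar_v}$.
\item For $v=v_i$, let $R_v$ be the whole lifting ring. It is formally smooth.
\item Otherwise, let $R_v$ be the reduced flat quotient with the inertial type of $\pi_v$ and any monodromy. Let $V_v$ be a lattice in the dual of the Schneider--Zink type of $\pi_v$. Then $R_v(V_v[1/p])=R_v$, and $(\pi_v\otimes V_v)^{K_v}$ is a line \cite[Theorem 3.7]{Sho}.
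\end{itemize}
In the last case $R_v/\varpi$ is generically reduced. Indeed, as the type has order prime to $p$, \cite[Corollary 2.4.13]{CHT} reduces this to unipotently ramified lifts. For these see the proof of \cite[Theorem 4.2.1]{LL}.

Put $R=\widehat\bigotimes_{v\in S}R_v$ and $V^p=\bigotimes V_v$, so that $\dim R=1+n^2|S|+f\binom n2$. We enlarge $E$ so that the components of all the $R_v$ and $R_v/\varpi$ are geometrically irreducible. Set
\[h=\dim H^1(G_{F,S},\ad\rbar(1))+2n^2,\qquad\kappa=nh-f\lceil n^2/2\rceil-|S|.\]

Fix $M\ge1$. The group $\rbar(G_{F(\zeta_p)})$ has no quotient of order $p$. So there is a Taylor--Wiles place $\fq\notin S$ with $q_\fq\equiv1\bmod p^{M+1}$ at which every class in $H^1(G_{F,S},\mu_p)$ vanishes. By the Greenberg--Wiles formula, there is a cyclic extension $F'/F$ of degree $p$ which is split at $S$ and ramified exactly at $\fq$. Let $\Theta$ be its Galois group, and fix an inert place $w$.

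The field $F'$ is totally real, and $\rbar(G_{F'(\zeta_p)})=\rbar(G_{F(\zeta_p)})$. By Lemma \ref{lem:image}(1), Theorem \ref{thm:lgc} applies at every place of $F'$.

For each $N$, the usual argument with enormous image \cite[\S6.2]{ACC} gives a set $Q_N$ of $h$ further Taylor--Wiles places of $F$, split in $F'(\zeta_{p^N})$, such that
\begin{equation}\label{eq:dual}
\ker\Big(H^1(G_{F,S\cup\{\fq,w\}},\ad\rbar(1))\to\bigoplus_{v\in Q_N}H^1(F_v,\ad\rbar(1))\Big)=0.
\end{equation}
The analogous kernel over $F'$ has the group in \eqref{eq:dual} as its $\Theta$-invariants. As $\Theta$ is a $p$-group, it also vanishes.

Let $\Delta=(k_\fq^\times/p^M)^n$ and $\Delta_N=\prod_{v'|Q_N}(k_{v'}^\times/p^N)^n$. Let $R_N$ classify the deformations of $\rbar|_{G_{F'}}$, equipped with a basis up to scalars at each place above $S$, which
\begin{itemize}
\item are unramified outside $S\cup Q_N\cup\{\fq\}$;
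\item give points of $R_v$ at the places above each $v\in S$; and
\item have inertial characters factoring through $\Delta$ at $\fq$, and through $\Delta_N$ above $Q_N$.
\end{itemize}
The group $\Theta$ acts on $R_N$, and the map $R^{\widehat\otimes p}\to R_N$ is equivariant for the cyclic permutation of the factors.

Let $\varpi'$ be a uniformizer of $F'_\fq$. Define $u_0,\dots,u_n\in R_N$ by subtracting constants from $\det r(\Frob_w)$ and from the $\gamma_i(\Art\,\varpi')$, so that they lie in the maximal ideal. Here $r$ is the universal deformation and $\Frob_w\in G_{F'}$. These elements are $\Theta$-invariant, because $\theta\varpi'/\varpi'$ reduces to a $p$-th root of unity, which is a $p^M$-th power in $k_\fq$.

\begin{lemma}\label{lem:presentation}
There is a $\Theta$-equivariant surjection
\[R_\infty:=R^{\widehat\otimes p}[[u_0,\dots,u_n]][[y_{j,\vartheta}:1\le j\le\kappa,\ \vartheta\in\Theta]]\to R_N,\]
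where $\Theta$ fixes the $u_i$ and permutes the $y_{j,\vartheta}$ freely. If $\delta_1,\dots,\delta_n$ are the standard generators of $\Delta$, then the $\delta_i-1$ are linearly independent in the relative cotangent space of $R_N$.
\end{lemma}
\begin{proof}
Let $T'$ be the tangent space of $R_N$ relative to $R^{\widehat\otimes p}$, and let $T$ be its analogue over $F$. The representation $\rbar$ is odd \cite{CLH}. So the Greenberg--Wiles formula and \eqref{eq:dual} give
\[\dim T=\kappa+n+1,\qquad\dim T'=p\kappa+n+1.\]
By \eqref{eq:dual} and Poitou--Tate duality, over either field we can prescribe a global class arbitrarily at $S\cup\{\fq,w\}$. This proves the last assertion. It also shows that the $du_i$ are independent on $T'$. So their common kernel $T_0'$ has dimension $p\kappa$.

Let $\xi'\in T_0'^\Theta$. The obstruction to descending its class to $F$ lies in $H^2(\Theta,\F)$. As $p\nmid n$ and $w$ is inert, we may compute it after taking the trace and restricting to $w$. It vanishes, since $du_0(\xi')=0$. The invariant framings also descend, so $\xi'$ comes from some $\xi\in T$. After adding an element of $\mathrm{Hom}(\Theta,\F)$, the trace of $\xi$ is trivial at $w$.

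Thus $\xi$ satisfies $n+1$ independent conditions, and $\dim T_0'^\Theta\le\kappa$. An $\F[\Theta]$-module of dimension $p\kappa$ with at most $\kappa$ Jordan blocks is free. Send the $y_{j,1}$ to lifts of an $\F[\Theta]$-basis of the dual of $T_0'$, and extend equivariantly.
\end{proof}

\subsection{Equivariant patching}\label{sec:patch}
We patch over $F'$ as in \cite{CG}, \cite[\S6.4]{ACC} and \cite[\S3]{GN}, keeping the actions of $\Theta$ and of the Hecke operators at the level of complexes. Put $\Gamma'=\Gamma^p$.

Let $\cT$ be the completed local ring of $\prod_{v'|S}\mathrm{PGL}_n$ at the identity. Frame the universal deformation at one place above each $v\in S$, and transport these framings by $\Theta$. This identifies $R_N$ equivariantly with the completed tensor product of $\cT$ and the unframed ring. Put $S_\infty=\cT[[\Z_p^{nph}]]$, with its permutation action and an equivariant surjection onto $\cT[\Delta_N]$.

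Let $K'_{0,N}$ be the level which is $K_v$ above each $v\in S$, Iwahori above $Q_N\cup\{\fq\}$, and maximal elsewhere. Let $K'_{1,N}$ be the kernel of its map to $\Delta\times\Delta_N$. Let $V$ be a finitely generated $\cO[\Gamma']$-module. Take the $K'_{1,N}$-invariant singular cochains of $\GL_n(F')\backslash X'\times\GL_n(\A_{F'}^\infty)$ with values in $V\otimes(V^p)^{\otimes p}$, giving the ad\`elic factor the discrete topology.

The commutative algebra $\bH_N$ generated by the spherical Hecke operators and the $t_{v,i}(a)$ acts on this complex. So does $\Theta$, if $V$ is $\Theta$-equivariant. Let $C_N(V)$ be the localization at $\fm'$ and at the $t_{v,i}(\varpi_v)-\alpha_i$. Fix a nonprincipal ultrafilter $\mathcal U$, and put
\[C_\infty(V)=\varprojlim_J\prod_{\mathcal U}(C_N(V)\otimes_\cO\cT)/J,\qquad C_\infty^0(V)=C_\infty(V)\otimes^{\mathbf L}_{\cO[\Delta]}\cO.\]
Here $J$ runs over the open ideals of $S_\infty$.

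At level $K'_{0,N}$, the localized cohomology is that of the level $K'$ obtained by dropping $Q_N$ and $\fq$ \cite[\S6.5]{ACC}; the proof of this is local at those places. Hence $C_\infty(V)$ has finitely generated cohomology over $S_\infty$. For the same reason, $C_\infty^0$ is given by a perfect complex of $S_\infty[\Gamma']$-modules, whose derived reduction modulo the augmentation ideal $\mathfrak a$ computes the cohomology at level $K'$.

The cohomology of $C_\infty(V)$ and of $C_\infty^0(V)$ is an inverse limit of groups to which Theorem \ref{thm:lgc} applies, tensored with quotients of $\cT$. So it is a finite $R_\infty$-module, and $S_\infty[\Delta]$ acts through the image of $R_\infty$. The ring $\prod_N(\bH_N\otimes\cT)$ acts on the complexes themselves. On cohomology it has the same image as $R_\infty$, since $R_N$ is topologically generated over $\cT$ by traces of Frobenius elements.

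By Lemma \ref{lem:presentation}, the $\delta_i-1$ act as elements $b_i\in R_\infty$ which are part of a system of coordinates over $R^{\widehat\otimes p}$. So $R_\infty^0=R_\infty/(b_1,\dots,b_n)$ is a power series ring in $p\kappa+1$ variables over $R^{\widehat\otimes p}$. By Theorem \ref{thm:lgc}(2), $C_\infty^0$ and $R_\infty^0$ satisfy the axioms of \cite{LL}. Finally,
\[\dim S_\infty-\dim R_\infty^0=pf\lceil n/2\rceil-1=:\ell_0,\]
which is the defect of $\GL_n/F'$.

For $v\in S$ prime to $p$, hypothesis (c) makes $r_\pi|_{G_{F_v}}$ a regular point of $R_v[1/p]$. Let $\fQ_v$ be the minimal prime of the component through it. Given $\sigma=\bigotimes\sigma_v\in W^?(\rhobar)$, choose minimal primes $\fp_v$ of $R_v/\varpi$ so that $\fp_v$ comes from $\mathcal C_{\sigma_v}$ for $v|p$, and $\fp_v\supset\fQ_v$ for $v\nmid p$. Let $\fp$ be the prime of $R_\infty^0$ generated by the $\fp_v$ in all $p$ factors.

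\begin{prop}\label{prop:length}
The integer $\lgth_\fp C_\infty^0(\sigma^{\otimes p})$ is prime to $p$.
\end{prop}
\begin{proof}
Let $\pi'$ be the base change of $\pi$ to $F'$ \cite{AC}. It is cuspidal, since $p>n$. By (b), there is a tame type $\tau$ over $F'$ with $(\pi'_p\otimes\sigma(\tau))^{K'_p}\ne0$. By Theorems \ref{thm:lgc} and \ref{thm:LL}(1), $\tau$ is $2n$-generic. So this space is a line.

The localization at $\fm'$ of the rational cohomology of $Y'(K')$ is cuspidal (cf.\ \cite[Theorem 2.4.10]{ACC}). It is therefore a semisimple Hecke module, and lies in $\ell_0+1$ consecutive degrees. By \cite[Lemma 6.2]{CG}, the complex $C^0_\infty(\sigma(\tau)^\circ)_{\mathfrak a}$ has a single cohomology group $H$. It lies in the top degree, and is Cohen--Macaulay of dimension $\dim R_\infty^0-1$.

The type $\tau$ quotient of $R_\infty^0$ is regular at the point defined by $\pi'$, by (c) and \cite{Kis}. As $H$ is a module over this ring, it is free at that point. Its rank is the dimension of the $\pi'$-eigenspace in the top degree.

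We compute this dimension place by place. Each real place contributes $2$ or $1$, according as $n$ is even or odd. Each place above $v_1$ or $v_2$ contributes $n!$, and the other places contribute $1$. So the rank is prime to $p$. Now apply Theorem \ref{thm:LL}(2) over $F'$, with $\fQ$ generated by the $\fQ_v$.
\end{proof}

\section{The main result}

\subsection{Weight elimination}
\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Suppose that $R\Gamma(Y(K),\sigma)_\fm\ne0$. Choose a cyclic extension $F'/F$ of degree $p$ which is split at $S$. Let $K'$ agree with $K$ above $S$ and be the standard maximal compact subgroup elsewhere. By Proposition \ref{prop:smith}, $R\Gamma(Y'(K'),\sigma^{\otimes p})_{\fm'}\ne0$.

By Lemma \ref{lem:image}(1) and Theorem \ref{thm:lgc}, the complex $R\Gamma(Y'(K'),\cO[\Gamma^p])_{\fm'}$ satisfies the axioms, with $S_\infty=\cO$ and $R^p$ a power series ring. Theorem \ref{thm:LL} over $F'$ now gives $\sigma\in W^?(\rhobar^{\mathrm{ss}})$.
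\end{proof}

\subsection{Modularity of the predicted weights}
\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Suppose that $\sigma\in W^?(\rhobar)$ does not lie in $W(\rbar)$. Choose the $\fp_v$ as above, and put $\overline R=R/(\fp_v)_v$.

After enlarging $\F$, choose a local homomorphism $x:\overline R\to\F[[t]]$ whose kernel lies in the smooth locus of $\overline R$ and on no other component of $R/\varpi$. Choose elements $a_i\in R$ whose differentials form a basis of the cotangent space of $\overline R$ at $x$. We now carry out \S\ref{sec:aux} and \S\ref{sec:patch}, with $M$ to be fixed below.

We first extend $x$ to a $\Theta$-invariant point of $R_\infty$. Deformations to $\F[t]/t^j$ are unobstructed at the places of $Q_N$ for $j\le p^N$. By \eqref{eq:dual} and Poitou--Tate duality, we can therefore lift $\rbar$ step by step to a representation of $G_{F,S\cup Q_N}$ over $\F[t]/t^{p^N}$, with framings at $S$ which induce $x$. Its restriction to $F'$ is a $\Theta$-invariant point of $R_N$ at which all the $\delta_i$ equal $1$. In the limit along $\mathcal U$ we get an invariant point $x:R_\infty\to\F[[t]]$ with $x(b_i)=0$.

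Let $\mathfrak x$ be the kernel of the induced map $R_\infty[[t]]\to\F[[t]]$. The local ring $B=(R_\infty/\varpi)[[t]]_{\mathfrak x}$ has residue field $k=\F((t))$. Its reduced quotient is regular, with regular system of parameters
\[\mathbf x=\big(\vartheta a_i-x(a_i),\ u_i-x(u_i),\ y_{j,\vartheta}-x(y_{j,1})\big)_{i,j,\vartheta}.\]
This sequence is permuted by $\Theta$.

Repeat the construction of $C_\infty(\sigma^{\otimes p})$ with $\cT[[t]]$ in place of $\cT$. Let $\bH$ be the localization of $\prod_N(\bH_N\otimes\cT[[t]])/\varpi$ at the prime corresponding to $\mathfrak x$, and let $C$ be the corresponding localization of the complex. Then $\bH$ is an algebra over $\Lambda=k[\Delta]$, which is the ring of \S\ref{sec:homological} with $g_i=\delta_i-1$ and $b=p^M$.

We lift $\mathbf x$ to a sequence in $\bH$ which is permuted by $\Theta$. For each free orbit, lift one element and take its translates. For the $u_i$, use the invariant Hecke operators $T_{w,n}$ and $t_{\fq,i}(\varpi')$, by Theorem \ref{thm:lgc}(1) and (3). We now check the hypotheses of Proposition \ref{prop:divisible}.

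\begin{enumerate}
\item Since $\sigma\notin W(\rbar)$, the Hochschild--Serre spectral sequence shows that $\fm$ does not occur with coefficients in $\sigma\otimes V^p$ at any level prime to $p$. By Proposition \ref{prop:smith}, the localized complexes at level $K'_{0,N}$ are Tate acyclic. Their ultraproduct is the derived reduction of $C_\infty^0(\sigma^{\otimes p})$ modulo the maximal ideal of $S_\infty$. By d\'evissage, passage to the limit, and inversion of invariant elements, $C^0$ is Tate acyclic. Its cohomology lies in degrees $[0,L]$, with $L=pD-1$.

\item The $b_i$ are part of a regular system of parameters of $B_{\mathrm{red}}$. So an invertible matrix over $\bH$ carries $\mathbf x$ to a sequence $(g_1+\nu_1,\dots,g_n+\nu_n,\mathbf z)$ with the following properties. The $\nu_i$ act on $H^*(C)$ through the nilradical of $B$, and $\mathbf z$ acts through lifts of a regular system of parameters of $B_{\mathrm{red}}/(b_i)_i$. We may take for $c$ the nilpotence degree of the nilradical of $R^{\widehat\otimes p}/\varpi$.

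\item The groups $H^j(C^0)$ are finite modules over $B/(b_i)_i$, whose only minimal prime comes from $\fp$. So $\Kos(C^0;\mathbf z)$ has finite-dimensional cohomology, and Serre's multiplicity formula gives
\[\chi(\Kos(C^0;\mathbf z))=\lgth_\fp C_\infty^0(\sigma^{\otimes p}).\]
\end{enumerate}

The length $a=\dim R_\infty-1$ of $\mathbf x$, and the integers $c$ and $L$, do not depend on $M$. So we may choose $M$ with $p^M\ge b_0$. Proposition \ref{prop:divisible} then shows that $p$ divides $\lgth_\fp C_\infty^0(\sigma^{\otimes p})$, which contradicts Proposition \ref{prop:length}.

Hence $W^?(\rhobar)\subset W(\rbar)$. The other inclusion is part (1).
\end{proof}

\end{document}
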